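\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}\newcommand{\F}{\mathcal F}\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}\newcommand{\LL}{\mathcal L}\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}\newcommand{\m}{\mathfrak m}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Td}{Td}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\RR}{RR}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\coker}{coker}

\begin{document}

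\title[Riemann-Roch for singular symplectic spaces]{A Riemann-Roch theorem for symplectic spaces with arbitrary analytic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Riemann-Roch theorem of Baum, Fulton and MacPherson to compact symplectic spaces which are only locally diffeomorphic to complex analytic spaces. The singularities are arbitrary, and no global complex structure or group action is assumed. It follows that the Todd class and the Hilbert polynomial of a normal compact K\"ahler space are symplectic invariants. The main step is to show that functorial resolution of singularities is compatible with non-holomorphic changes of charts, so that every reduced space of this kind has a canonical symplectic resolution. For singular reductions by circle actions which are free off the fixed point set of the zero level, the resulting Riemann-Roch number is the invariant Riemann-Roch number.
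\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact K\"ahler manifold and $L$ a holomorphic line bundle with $c_1(L)=[\omega]$. In the Hirzebruch-Riemann-Roch formula
\[
\chi(X,L)=\int_X e^{\omega}\Td(X),
\]
the right-hand side depends only on $\omega$. Thus $\chi(X,L)$ is a symplectic invariant. It also keeps a meaning on every prequantized compact symplectic manifold, as the index of a Spin$^c$-Dirac operator. Geometric quantization relies on both facts.

If $X$ is a singular complex space, the formula remains true with the \emph{Todd class} $\Td_*(X)\in H_*(X,\Q)$ of Baum, Fulton and MacPherson \cite{BFM75}. This is the Chern character of a class in the K-homology group $K_0(X)$ attached to the structure sheaf \cite{BFM79,Lev}. Its construction uses the holomorphic equations of $X$ and all their syzygies, and in general there is not even a virtual tangent bundle from which it could be computed. So neither of the two facts above is apparent for singular $X$.

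The difficulty is familiar from symplectic reduction. Sjamaar \cite{Sja} expressed the multiplicities of a K\"ahler quantization through the Todd class of the singular quotient, and raised the problem of understanding this in symplectic terms. Meinrenken and Sjamaar \cite{MS} pointed out that the theorems of \cite{BFM79,Lev} are unavailable without a global complex structure, and worked with desingularizations instead. For circle actions, Delarue, Ioos and Ramacher \cite{DIR} found a formula in terms of symplectic invariants of the strata. All these works use a presentation of the space as a quotient. Here we establish both facts for spaces with arbitrary analytic singularities.

To state the results, call a function on a complex space \emph{smooth} if it locally extends smoothly to an ambient $\C^N$. A \emph{symplectic space} is a compact space $X$ covered by complex spaces, the \emph{charts}, with smooth transition maps, together with a closed $2$-form $\omega$ that tames the complex structure of each chart on the Zariski tangent spaces. Precise definitions are in Section \ref{sec:setup}. Compact symplectic manifolds and compact K\"ahler spaces are examples. Words such as reduced, normal or rational refer to the charts.

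\begin{thm}\label{thm:A}
Every symplectic space $(X,\omega)$ has a fundamental class $[X]\in K_0(X)$ with the following properties.
\begin{enumerate}
\item The class does not depend on the choice of an atlas tamed by $\omega$. If $X$ is a manifold, it is the class of the Spin$^c$-Dirac operator. If $X$ is a K\"ahler space, it is the Baum-Fulton-MacPherson-Levy class of $\OO_X$.
\item If $X$ is reduced, the functorial resolutions of the charts glue to a smooth map $\pi:\widetilde X\to X$ from a closed manifold, which carries a canonical deformation class of symplectic forms.
\item If $X$ is reduced, there are finitely many closed symplectic manifolds $Z_j$, smooth maps $g_j$ from $Z_j$ to the locus of non-rational singularities of $X$, and classes $V_j\in K^0(Z_j)$ such that for every line bundle $L$ prequantizing $\omega$ and all $m\in\mathbb Z$, the integer $\RR(X,L^m):=\langle L^m,[X]\rangle$ is given by
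\begin{equation}\label{eq:RR}
\RR(X,L^m)=\int_{\widetilde X}e^{m\pi^*\omega}\Td(\widetilde X)+\sum_j\int_{Z_j}e^{mg_j^*\omega}\ch(V_j)\Td(Z_j).
\end{equation}
\end{enumerate}
\end{thm}

The sum over $j$ is canonical, although its individual terms are not. In fact $[X]$ is the value on $\OO_X$ of a unique Grothendieck-Riemann-Roch transformation, constructed in Theorem \ref{thm:GRR} for the wider class of almost complex spaces. Our second result shows that it is enough to know $\omega$ on the regular part.

\begin{thm}\label{thm:B}
Let $(X,\omega)$ and $(X',\omega')$ be reduced, locally irreducible symplectic spaces, for instance normal compact K\"ahler spaces. Let $\phi:X\to X'$ be a homeomorphism such that $\phi$ and $\phi^{-1}$ are smooth and $\phi^*\omega'=\omega$ on the regular part. Then
\[
\phi_*[X]=[X']\quad\text{in }K_0(X'),
\]
and $\phi$ lifts to a diffeomorphism $\widetilde X\to\widetilde X'$ which preserves the deformation classes of symplectic forms. In the K\"ahler case, $\phi_*\Td_*(X)=\Td_*(X')$, and $\chi(X,L^m)=\chi(X',L'^m)$ for all $m$ whenever $L,L'$ are holomorphic line bundles with $c_1(L)=[\omega]$ and $c_1(L')=[\omega']$.
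\end{thm}

\begin{cor}\label{cor:C}
Suppose in Theorem \ref{thm:B} that $X,X'$ are projective varieties and $\omega,\omega'$ are K\"ahler forms. Then $\phi$ preserves the Hirzebruch class $T_{y*}$ of \cite{BSY}, and $X$ is uniruled if and only if $X'$ is.
\end{cor}

Infinite differentiability is needed in Theorem \ref{thm:B}. For every finite $r$ there are locally irreducible projective curves which are $C^r$-symplectomorphic and have different Hilbert polynomials (Proposition \ref{prop:sharp}).

Let us compare these results with other earlier work. Gromov \cite[p.~343]{Gro} asked for a notion of singular variety suited to symplectic topology, and Farajzadeh Tehrani, McLean and Zinger \cite{FMZ} developed one for normal crossings. The notion used here allows all analytic singularities, at the price of fixing their smooth type. On the local side, Ephraim \cite{Eph} showed that the smooth type of an irreducible germ determines its complex analytic type up to conjugation of its Cartesian factors; see also \cite{HM}. That is a statement about one germ at a time. It does not compare global classes, which depend on how the germs are assembled along non-isolated singularities.

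Our main tool is Proposition \ref{prop:glue}. A change of charts need not be holomorphic, but formally it differs from a holomorphic one by the exponential of a holomorphic vector field with antiholomorphic coefficients. Canonical ideals are stable under all vector fields, an observation that goes back to Seidenberg \cite{Sei}. By Malgrange's theorems \cite{Mal} they therefore glue as ideals of smooth functions. Together with Temkin's functorial resolution \cite{Tem}, this makes projective geometry over $X$ possible. The Riemann-Roch transformation is then obtained by adapting the arguments of Atiyah and Hirzebruch \cite{AH} for manifolds and the d\'evissage of Fulton \cite{Ful}, \cite[\S18.3]{FulIT}.

One limitation should be stated. A singular symplectic quotient also has the Poisson algebra of \cite{SL}, which is in general larger than the algebra of smooth functions used here, and the reduced form need not be smooth in our sense. In Proposition \ref{prop:circle} we show that the quotients considered in \cite{DIR} are almost complex spaces whose Riemann-Roch number is the invariant one. We do not prove this for general compact groups.

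Section \ref{sec:setup} contains the definitions. Section \ref{sec:schemes} develops projective geometry over an almost complex space, and Section \ref{sec:res} constructs resolutions. The Riemann-Roch transformation is built in Section \ref{sec:GRR}. Section \ref{sec:final} contains the proofs of the results above and the examples.

\section{Background and setup}\label{sec:setup}

\subsection{Smooth functions on complex spaces}
Let $Y$ be a complex space, not necessarily reduced, given locally by a coherent ideal $I$ on an open set $\Omega\subset\C^N$. Write $C^\infty$ for complex valued smooth functions. The quotients $C^\infty_\Omega/(I,\bar I)$ define a soft sheaf $\A_Y$ of local rings. A \emph{smooth map} between complex spaces is a morphism of these ringed spaces which is locally induced by a smooth map of ambient open sets. By Hadamard's lemma it is determined by the pullbacks of the coordinates. It has a real linear differential on the Zariski tangent spaces $T_yY$. The completion of the stalk at $y$ is
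\[
\widehat\A_y=R\hot\bar R,\qquad R=\widehat\OO_{Y,y}.
\]

\begin{thm}[Malgrange]\label{thm:Mal}
\begin{enumerate}
\item $\A_y$ is faithfully flat over $\OO_{Y,y}$.
\item If $\F$ is coherent, a section of $\F\otimes\A_Y$ over an open set vanishes as soon as its image in $\F_y\otimes\widehat\A_y$ vanishes at every point of that set.
\item If $Y$ is reduced and locally irreducible, $\A_Y$ is the sheaf of functions on $Y$ which locally extend smoothly to $\C^N$.
\end{enumerate}
\end{thm}

Indeed, by \cite[Ch.~VI, \S\S1, 3]{Mal}, smooth germs are flat over real analytic germs, membership in a module generated by finitely many analytic sections can be tested on Taylor series, and the smooth ideal of a coherent real analytic set is generated by analytic functions. One applies this to the real analytic space defined by $(I,\bar I)$. Its complexification $Y\times\bar Y$ is flat over $Y$, and in case (3) it is reduced and locally irreducible.

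\subsection{Almost complex and symplectic spaces}
Let $X$ be a compact Hausdorff space with a sheaf of $\C$-algebras $\A$. An \emph{atlas} is a finite open cover by complex spaces $(U_a,\OO_a)$ with identifications $\A|_{U_a}=\A_{U_a}$ such that the transition maps are smooth. Two atlases are \emph{equivalent} if their union is an atlas. A \emph{refinement} is an atlas whose charts are open subsets of some of the given charts. The real vector space $T_xX$ carries one complex structure $J_a$ for each chart containing $x$.

\begin{definition}
The space $X$ with its atlas is an \emph{almost complex space} if for every $x\in X$ no convex combination of the $J_a$ on $T_xX$ has a real eigenvalue.
\end{definition}

A \emph{closed $2$-form} on $X$ is a family of real skew forms on the spaces $T_xX$ which is locally induced by a closed smooth form on the ambient space of a chart. It \emph{tames} the atlas if $\omega(v,J_av)>0$ for all $a$ and $v\neq0$. A tamed atlas is almost complex, because $\omega(v,Av)>0$ for each convex combination $A$.

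\begin{definition}
A \emph{symplectic space} is a space $X$ with an equivalence class of atlases and a closed $2$-form $\omega$ taming one of them. A smooth Hermitian line bundle \emph{prequantizes} $\omega$ if it has a connection with curvature $-2\pi i\omega$.
\end{definition}

We use the following standard piece of linear algebra to average complex structures.

\begin{lem}\label{lem:j}
For a real endomorphism $A$ without real eigenvalues,
\[
j(A):=\lim_{s\to\infty}\frac1\pi\int_{-s}^s(t-A)^{-1}\,dt
\]
is a complex structure depending smoothly on $A$, and $j(A)=A$ if $A^2=-1$. A linear map intertwining $A$ and $A'$ intertwines $j(A)$ and $j(A')$. If $\omega(v,Av)>0$ for all $v\ne0$, then $\omega$ tames $j(A)$.
\end{lem}
\begin{proof}
The operator $j(A)$ equals $\pm i$ on the generalized eigenspaces with $\pm\operatorname{Im}\lambda>0$. This gives all claims but the last. For $v=(t-A)w$ one has $\omega(v,(t-A)^{-1}v)=\omega(w,Aw)>0$, which gives the last.
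\end{proof}

A closed almost complex manifold $(X,J)$ becomes an almost complex space by taking small charts whose complex structures are close to $J$.

\subsection{K-theory}\label{ssec:K}
A closed almost complex manifold $P$, possibly with components of different dimensions, has a class $[P]\in K_0(P)$ given by its Spin$^c$-Dirac operator. Suppose that a $C^\infty_P$-module locally has finite resolutions by free modules of finite rank. Since $C^\infty_P$ is soft and $P$ is compact, it has a global finite resolution by vector bundles. It thus has a class in $K^0(P)$, additive in exact sequences. If the module is supported on a closed submanifold $Z$, this class comes from $K^0(P,P\setminus Z)$ and can be computed from any resolution near $Z$. For an almost complex submanifold $i:Z\to P$, the Gysin map $i_!$ is multiplication by the Koszul complex of the normal bundle, and $i_!\xi\cap[P]=i_*(\xi\cap[Z])$. See \cite{AH,BFM79}.

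\section{Projective geometry over an almost complex space}\label{sec:schemes}

Fix an almost complex space $X$ with atlas $(U_a,\OO_a)$.

\subsection{Schemes and coherent sheaves}
Let $Y_a\to U_a$ be a projective morphism of complex spaces and $x\in U_a$. By relative GAGA \cite{Hak}, the germ of $Y_a$ over $x$ corresponds to a projective scheme over $\OO_{a,x}$, compatibly with morphisms, coherent sheaves and higher direct images. Write $Y_a(x)$ for the base change of this scheme to $\A_x$, and similarly $\N_a(x)$ for a coherent sheaf $\N_a$ on $Y_a$. These objects are already defined over the ring $\A(W)$ for small neighborhoods $W$ of $x$.

A \emph{gluing} of $Y_a$ and $Y_b$ is a family of isomorphisms $Y_a(x)\simeq Y_b(x)$ of $\A_x$-schemes, $x\in U_a\cap U_b$, which comes near each point from a single isomorphism over some $\A(W)$. This is an isomorphism of relative schemes in the sense of \cite{Hak}. Gluings of sheaves are defined in the same way.

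\begin{definition}
An \emph{$X$-scheme} $p:Y\to X$ consists of projective morphisms $Y_a\to U_a$ and gluings satisfying the cocycle condition. A \emph{coherent sheaf} $\N$ on $Y$ consists of coherent sheaves $\N_a$ on $Y_a$ and gluings satisfying the cocycle condition. We require that $Y$ carry a coherent sheaf $\LL$ which is invertible and relatively ample in every chart. \emph{Morphisms} of $X$-schemes, or of sheaves, are families of holomorphic morphisms in the charts which commute with the gluings. We call $Y$ \emph{nonsingular} if all $Y_a$ are manifolds.
\end{definition}

We write $Y(x)$ for the common value of the $Y_a(x)$. The space $X$ is itself an $X$-scheme, with structure sheaf $\OO_X=(\OO_a)$.

\begin{lem}\label{lem:ops}
The coherent sheaves on an $X$-scheme form an abelian category. The following can all be formed chart by chart: tensor products, pullbacks, annihilators, closed subschemes and blow-ups of coherent ideals, projective bundles, fiber products, and higher direct images with their long exact and Leray sequences.
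\end{lem}
\begin{proof}
Each construction, like the formation of kernels and cokernels, commutes with flat base change. By Theorem \ref{thm:Mal}(1), the objects constructed in the charts $a$ and $b$ both become, over $\A_x$, the result of the same construction performed over $\A_x$. This gives isomorphisms satisfying the cocycle condition. The base change maps exist over $\A(W)$, and the objects from the charts are of finite presentation. So, for small $W$, the isomorphism at $x$ is defined over $\A(W)$ and is compatible with those maps. It then induces the isomorphisms at all points of $W$.
\end{proof}

Statements such as the vanishing of $R^ip_*(\N\otimes\LL^m)$ at a point, or the nilpotence of an ideal to a given order, do not depend on the chart, by faithful flatness. As $X$ is compact, the integers involved can be chosen uniformly.

Let $G(Y)$ be the Grothendieck group of coherent sheaves on $Y$. A morphism $f$ induces $f_!=\sum(-1)^iR^if_*$, and $(gf)_!=g_!f_!$. If $B\subset Y$ is a closed subscheme, filtration by the powers of its ideal identifies $G(B)$ with the Grothendieck group of sheaves on $Y$ supported on $B$.

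\subsection{The underlying space}

\begin{prop}\label{prop:real}
The charts $Y_a$ of an $X$-scheme glue to an almost complex space $|Y|$, and morphisms induce smooth maps. The sheaves $\N_a\otimes\A_{Y_a}$ glue to an $\A_{|Y|}$-module $\N^\infty$, and $\N\mapsto\N^\infty$ is exact.
\end{prop}
\begin{proof}
Near $x\in U_a\cap U_b$, embed $Y_a$ and $Y_b$ in trivial projective bundles by systems of generators $s$ of $p_*\LL_a^m$ and $s'$ of $p_*\LL_b^m$, with $m$ large. Then $s'=Hs$ for a matrix $H$ over $\A$, and conversely. The map
\begin{equation}\label{eq:trans}
(x,[z])\longmapsto(x,[H(x)z])
\end{equation}
is defined near $Y_a$. It pulls the equations of $Y_b$ back into the ideal generated by those of $Y_a$, and likewise for their conjugates. Hence it defines a smooth map from $Y_a$ to $Y_b$. Its effect on affine coordinates is prescribed by the gluing. So it is independent of the choices, satisfies the cocycle condition and is compatible with morphisms. The glued space $|Y|$ is proper over $X$.

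By construction, for $y$ over $x$ there is a morphism
\begin{equation}\label{eq:pt}
\Spec\A_{|Y|,y}\longrightarrow Y(x)
\end{equation}
which is independent of the chart. Pulling back the gluings of $\N$ along it defines $\N^\infty$. Exactness follows from Theorem \ref{thm:Mal}(1).

Finally, $dp:T_y|Y|\to T_xX$ intertwines the structures $J_a$. These all agree on $\ker dp$, because \eqref{eq:trans} is holomorphic on the fibers. A convex combination of them thus has no real eigenvalue on $\ker dp$ or on the image of $dp$, and hence none at all.
\end{proof}

Fix a smooth partition of unity $(\rho_a)$ subordinate to $(U_a)$. On every nonsingular $X$-scheme we get an almost complex structure
\begin{equation}\label{eq:J}
J:=j\Big(\sum_a\rho_aJ_a\Big).
\end{equation}
By Lemma \ref{lem:j}, all morphisms are pseudoholomorphic. The homotopy class of $J$ does not change if we change $(\rho_a)$ or refine the atlas. The next lemma is Thurston's familiar argument.

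\begin{lem}\label{lem:symp}
Let $Y$ be a nonsingular $X$-scheme. There is a closed $2$-form $\eta$ on $|Y|$ taming $J$ on $\ker dp$. If a closed form $\omega$ tames the atlas of $X$, then for any such $\eta$ and all small $\varepsilon>0$ the form $p^*\omega+\varepsilon\eta$ tames $J$.
\end{lem}
\begin{proof}
For large $m$, finitely many global generators of $(p_*\LL^m)^\infty$ define a smooth map $|Y|\to\PP^r$ whose differential is injective and complex linear on $\ker dp$. Let $\eta$ be the pullback of the Fubini-Study form. By Lemma \ref{lem:j}, $p^*\omega(v,Jv)\geq0$, with equality only on $\ker dp$. The claim follows from the compactness of the unit sphere bundle.
\end{proof}

\section{Resolution of singularities}\label{sec:res}

\subsection{Formal changes of charts}
Let $x\in U_a\cap U_b$, and let $R_a,R_b\subset\widehat\A_x$ be the completed local rings of the two charts, with maximal ideals $\m_a,\m_b$. Let $y$ be a point over $x$ of an $X$-scheme $Y$. Write $S_a,S_b$ for the completed local rings of $Y_a,Y_b$ at $y$, and $\Sigma$ for that of $Y(x)\otimes\widehat\A_x$. Since $\widehat\A_x=R_a\hot\bar R_a$, we have $\Sigma=S_a\hot\bar R_a$. Choose a topological basis $(q_k)$ of $\bar\m_a$ over $\C$, adapted to the powers of $\bar\m_a$.

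\begin{lem}\label{lem:formal}
There are an isomorphism $\psi:S_b\to S_a$ and $\C$-linear derivations $D_k$ of $S_a$ such that the natural map $S_b\to\Sigma$ equals
\[
\exp\Big(\sum_kD_k\otimes q_k\Big)\circ\psi .
\]
The only property of the two charts needed for this is that $J_a+J_b$ is invertible on $T_xX$.
\end{lem}
\begin{proof}
A covector of type $(1,0)$ for $J_b$ and of type $(0,1)$ for $J_a$ annihilates the image of $J_a+J_b$, so it vanishes. The cotangent space of $\widehat\A_x$ is therefore the direct sum of those of $R_b$ and $\bar R_a$, and the multiplication map
\[
\mu:R_b\hot\bar R_a\longrightarrow\widehat\A_x
\]
is onto. Reducing modulo $\bar\m_a$ gives a surjection $R_b\to R_a$. By symmetry there is a surjection $R_a\to R_b$. A surjective endomorphism of a Noetherian ring is injective, so $R_a\simeq R_b$. The source and target of $\mu$ are then isomorphic, and $\mu$ is bijective for the same reason.

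It follows that $\Sigma=S_b\hot_{R_b}\widehat\A_x=S_b\hot\bar R_a$. We obtain an $\bar R_a$-isomorphism $S_b\hot\bar R_a\to S_a\hot\bar R_a$. Let $\psi$ be its reduction modulo $\bar\m_a$. The isomorphism is then $g\circ(\psi\otimes1)$, where $g$ is an $\bar R_a$-automorphism of $\Sigma$ congruent to the identity modulo $\bar\m_a$. The series $\log g$ converges $\bar\m_a$-adically to an $\bar R_a$-linear derivation with values in $\bar\m_a\Sigma$. Expanding it in the basis $(q_k)$ gives the $D_k$.
\end{proof}

\begin{prop}\label{prop:glue}
Let $Y$ be an $X$-scheme and let $I_a\subset\OO_{Y_a}$ be coherent ideals. Assume that their completed stalks are stable under all $\C$-linear derivations, and correspond to each other under all $\C$-isomorphisms between completed local rings of the charts. Then $(I_a)$ is a coherent ideal on $Y$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:formal}, $I_a\Sigma=I_b\Sigma$ at every point $y$ over $U_a\cap U_b$. The scheme $Y(x)\otimes\widehat\A_x$ is projective over a Noetherian local ring, so its closed points are the points $y$ over $x$. Hence $I_a$ and $I_b$ generate the same ideal on it.

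Now a local section of $p_*(I_b\LL_b^m)$ defines, through the gluing, a section of
\[
p_*(\LL_a^m/I_a\LL_a^m)\otimes\A .
\]
By flat base change and what we just showed, this section vanishes over $\widehat\A_x$ for every $x$. By Theorem \ref{thm:Mal}(2) it is zero. For large $m$ these sections generate $I_b\LL_b^m$, so $I_b(x)\subset I_a(x)$. The reverse inclusion follows by symmetry.
\end{proof}

The nilradical satisfies the hypotheses, since it commutes with completion for analytic local rings and is stable under derivations in characteristic zero. So every $X$-scheme has a reduction $Y_{\rm red}$.

\subsection{Gluing the functorial resolutions}
Recall that a morphism of Noetherian schemes is \emph{regular} if it is flat with geometrically regular fibers.

\begin{thm}[{\cite[Theorem 1.2.1]{Tem}}]\label{thm:Tem}
Every reduced excellent Noetherian $\Q$-scheme $T$ has a finite sequence of blow-ups, with centers over the singular locus, ending in a regular scheme. For every regular morphism $T'\to T$, the sequence of $T'$ is the pullback of the sequence of $T$ with the empty blow-ups omitted.
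\end{thm}

We need a single ideal in place of a sequence. Fix $T$. Call a scheme $T'$ of the same kind \emph{modelled on $T$} if the spectrum of its completed local ring at each closed point has a regular morphism to $T$.

\begin{lem}\label{lem:ideal}
Each $T'$ modelled on $T$ has an ideal $I(T')$, trivial on the regular locus, whose blow-up is the resolution of Theorem \ref{thm:Tem}. These ideals are compatible with all regular morphisms between schemes modelled on $T$.
\end{lem}
\begin{proof}
Take the sequence of $T\sqcup T'$ and restrict it to $T'$, keeping the empty blow-ups. No step is empty over $T$. To see this, suppose a center meets the fiber over a closed point of $T'$, and let $S$ be the spectrum of the completed local ring there. The morphisms $S\to T'$ and $S\to T$ give two surjective regular morphisms $T\sqcup T'\sqcup S\to T\sqcup T'$. Both pull the sequence back to the same sequence, without omissions. So the center is nonempty over $T$.

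The restricted sequences are therefore all indexed by the steps for $T$. For a regular morphism $T''\to T'$, functoriality for $T\sqcup T'\sqcup T''\to T\sqcup T'$ shows that they are compatible step by step.

Two consecutive steps can be merged. Let $\beta:T_1\to T'$ be the blow-up of $I$, and let $I_1$ be an ideal on $T_1$. For large $m$ we have $\beta_*(I^m\OO_{T_1})=I^m$, and $I^mI_1$ is generated by its direct image $I'\subset I^m$. The blow-up of $I_1$ is then the blow-up of $II'$ on $T'$. This construction commutes with flat base change, and the conditions on $m$ can be checked on completed local rings. So an $m$ that works for $T$ works for every $T'$. Repeating this gives $I(T')$.
\end{proof}

\begin{thm}\label{thm:res}
Every reduced $X$-scheme $Y$ has a coherent ideal, trivial on the regular locus, whose blow-up $\pi:\widetilde Y\to Y$ is the functorial resolution in each chart. In particular $\widetilde Y$ is a nonsingular $X$-scheme.
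\end{thm}
\begin{proof}
Consider compact subsets $K$ of the charts $Y_a$ cut out by small closed polydiscs. The rings $\OO(K)$ are Noetherian \cite{Fri} and excellent \cite[Theorem 102]{Mat}, and their maximal ideals are the points of $K$. Choose finitely many such sets covering $|Y|$, and let $T$ be the disjoint union of their spectra.

By Lemma \ref{lem:formal}, the completed local rings of different charts at the same point are isomorphic. Hence every $\Spec\OO(K)$, in every chart, is modelled on $T$. So are $\Spec S$ and $\Spec S[[t]]$ for each completed local ring $S$ of a chart. The maps $\OO(K)\to S\to S[[t]]$ are regular. Lemma \ref{lem:ideal} thus gives coherent ideals $I_a$ on the $Y_a$ whose completed stalks are the ideals $I(\Spec S)$, and these correspond under all isomorphisms.

If $D$ is a derivation of $S$, then $\exp(tD)$ is an automorphism of $S[[t]]$. It preserves $I(\Spec S[[t]])=I(\Spec S)S[[t]]$. Taking the coefficient of $t$ shows that $D$ preserves $I(\Spec S)$. Now apply Proposition \ref{prop:glue} and Lemma \ref{lem:ops}.
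\end{proof}

The transition maps of $|\widetilde Y|$ extend those of the regular part of $|Y|$, which is dense. So the manifold $|\widetilde Y|$ does not depend on the choice of the ideal.

\section{The Riemann-Roch transformation}\label{sec:GRR}

\subsection{Nonsingular schemes}
Let $\N$ be a coherent sheaf on a nonsingular $X$-scheme $Y$. By Hilbert's syzygy theorem and flatness, $\N^\infty$ locally has finite free resolutions. Using \eqref{eq:J} and Section \ref{ssec:K}, we define a homomorphism $G(Y)\to K_0(|Y|)$ by
\begin{equation}\label{eq:tau}
\tau_Y(\N):=[\N^\infty]\cap[\,|Y|\,].
\end{equation}

\begin{prop}\label{prop:smooth}
For every morphism $g:Z\to Y$ of nonsingular $X$-schemes, $g_*\tau_Z=\tau_Yg_!$.
\end{prop}
\begin{proof}
\emph{Step 1: factorization.} Let $\N$ be a coherent sheaf on $Z$. Base change along \eqref{eq:pt} makes $Z$ a $|Y|$-scheme with charts $Z_a\to Y_a$, and $\N$ a coherent sheaf on it. This changes neither $|Z|$ nor $\N^\infty$. Nor does it change $(R^ig_*\N)^\infty$. Indeed, the base change map for $R^ig_*$ along \eqref{eq:pt} is independent of the chart, and it is an isomorphism because in any chart both sides are flat base changes of $R^ig_*\N_a$. So we may assume that $Y=X$ is a manifold.

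Take $\LL$ relatively very ample, and choose a surjection $\A^{r+1}\to(g_*\LL)^\infty$. Over a local ring, two surjections from the same finite free module onto a module differ by an automorphism. So our surjection is locally holomorphic after a smooth change of basis. After refining the atlas, it comes from a surjection $\E\to g_*\LL$ of coherent sheaves, with $\E$ locally free and $\E^\infty=\A^{r+1}$. Then $g$ is a closed embedding $i:Z\to P:=\PP(\E)$ followed by the projection $p:P\to X$. We treat the two maps separately.

\emph{Step 2: the embedding.} Let $\I\subset C^\infty_P$ be the ideal generated by the holomorphic equations of $Z$, without their conjugates. Put $\B=C^\infty_P/\I=(i_*\OO_Z)^\infty$. In each chart, both $\B$ and its quotient $C^\infty_Z$ are flat over $\OO_Z$.

A locally free $\B$-module of finite rank has the form $V\otimes\B$ for a vector bundle $V$ on a tubular neighborhood of $|Z|$. To see this, extend its restriction to $|Z|$ to a bundle $V$, lift the identity using softness, and apply Nakayama's lemma. Hence $(i_*\N)^\infty$, which is $\N\otimes_{\OO_Z}\B$ in each chart, has a finite resolution by modules $V_k\otimes\B$. By flatness, tensoring it over $\B$ with $C^\infty_Z$ gives a resolution of $\N^\infty$. Thus
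\[
[\N^\infty]=\sum_k(-1)^k[V_k|_Z],\qquad[(i_*\N)^\infty]=\sum_k(-1)^k[V_k\otimes\B].
\]

In the same way, write $\I/\I^2=N^*\otimes\B$ and lift this to a map $s:N^*\to\I$, that is, a section of $N$. Near $|Z|$, the components of $s$ differ from holomorphic coordinates defining $Z$ by an invertible smooth matrix. So the Koszul complex of $s$ resolves $\B$ near $|Z|$. Moreover $ds:TP|_Z\to N$ is onto, has kernel $TZ$, and is complex linear for every $J_a$, hence for $J$. Thus $N$ is the complex normal bundle and $[V_k\otimes\B]$ is the Gysin image of $[V_k|_Z]$. This proves the claim for $i$.

\emph{Step 3: the projection.} Here $|P|=X\times\PP^r$. The structure $J$ is standard on the fibers and projects to that of $X$, so it is homotopic to the product structure. Let $\N$ be coherent on $P$. Consider the graded module $\bigoplus_{m\ge0}(p_*\N(m))^\infty$ over $\A[z]=\A[z_0,\dots,z_r]$. Locally it is a flat base change of a finitely generated graded module over a polynomial ring with regular coefficient ring. It therefore locally has finite graded free resolutions. By softness and compactness it has a global finite resolution with terms $\bigoplus_dV_{k,d}\otimes\A[z](-d)$, where the $V_{k,d}$ are finitely many vector bundles on $X$.

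The associated complex of $C^\infty_P$-modules resolves $\N^\infty$, again by flatness. Using this complex, and the part of large degree $m$ of the graded resolution, we get
\[
[\N^\infty]=\sum_{k,d}(-1)^k[V_{k,d}\boxtimes\OO(-d)],\qquad
[(p_*\N(m))^\infty]=\sum_{k,d}(-1)^k\binom{m-d+r}{r}[V_{k,d}].
\]
The binomial coefficient is the index of $\OO(m-d)$ on $\PP^r$, and $R^ip_*\N(m)=0$ for $i>0$ and large $m$. So $p_*\tau_P(\N(m))=\tau_X(p_!\N(m))$ for large $m$.

Finally, tensor $\N(m)$ with the exact Koszul complex with terms $\Lambda^k\E(-k)$. Since $\E^\infty$ is trivial, this shows that both sides, as functions of $m$, have vanishing difference of order $r+1$. They therefore agree for all $m$, including $m=0$.
\end{proof}

\subsection{Arbitrary schemes}

\begin{lem}\label{lem:gen}
For every $X$-scheme $Y$, the group $G(Y)$ is generated by the images of $g_!$ for morphisms $g:Z\to Y$ with $Z$ nonsingular.
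\end{lem}
\begin{proof}
Use induction on $\dim Y$. As $G(Y_{\rm red})=G(Y)$, we may assume $Y$ reduced. Let $\pi:\widetilde Y\to Y$ be as in Theorem \ref{thm:res}, with center $B$. For any $\F$, the class $[\F]-\pi_![\pi^*\F]$ comes from $G(B)$, and $\dim B<\dim Y$.
\end{proof}

\begin{thm}\label{thm:GRR}
Let $X$ be an almost complex space. There is a unique family of homomorphisms
\[
\tau_Y:G(Y)\longrightarrow K_0(|Y|),
\]
indexed by the $X$-schemes $Y$, which is given by \eqref{eq:tau} for nonsingular $Y$ and satisfies $f_*\tau_Y=\tau_{Y'}f_!$ for all morphisms $f:Y\to Y'$. It is compatible with refinement of the atlas.
\end{thm}
\begin{proof}
It suffices to construct for each $Y$ a homomorphism $\tau_Y$ such that
\begin{equation}\label{eq:char}
\tau_Y\,g_!=g_*\tau_Z\quad\text{for all }g:Z\to Y\text{ with }Z\text{ nonsingular},
\end{equation}
where $\tau_Z$ is given by \eqref{eq:tau}. All assertions then follow from Lemma \ref{lem:gen}. We use induction on $\dim Y$, starting with the empty scheme, and may assume $Y$ reduced. Let $\pi:\widetilde Y\to Y$ and $B$ be as above, and put $E=\widetilde Y\times_YB$. We regard $\tau_B$ as taking values in $K_0(|Y|)$.

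If $\K$ is a sheaf on $\widetilde Y$ supported on $E$, then
\begin{equation}\label{eq:E}
\pi_*\tau_{\widetilde Y}(\K)=\tau_B(\pi_!\K).
\end{equation}
Indeed, by Lemma \ref{lem:gen} we may replace $[\K]$ by $h_!\alpha$ with $h:Z\to E$ and $Z$ nonsingular. Both sides then equal $(\pi h)_*\tau_Z(\alpha)$, by Proposition \ref{prop:smooth} and by \eqref{eq:char} for $B$.

Consider triples $(\F,\N,u)$, where $\F$ is a sheaf on $Y$, $\N$ is a sheaf on $\widetilde Y$, and $u:\F\to\pi_*\N$ is an isomorphism off $B$. Put
\begin{align*}
\delta(u)&:=[\ker u]-[\coker u]-\sum_{i>0}(-1)^i[R^i\pi_*\N]\in G(B),\\
t(\F,\N,u)&:=\pi_*\tau_{\widetilde Y}(\N)+\tau_B(\delta(u)).
\end{align*}
A short exact sequence of triples gives a morphism from the exact sequence of the sheaves $\F$ to the long exact sequence of the $R^i\pi_*\N$. Its kernel and cokernel are complexes supported on $B$ with the same cohomology up to a shift by two. So they have the same Euler characteristic in $G(B)$. This shows that $\delta$, and hence $t$, is additive. By \eqref{eq:E}, $t$ vanishes on triples $(0,\K,0)$.

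The map $\pi^*\F\to\N$ adjoint to $u$ has kernel and cokernel supported on $E$. Factoring it through its image, we see that $t(\F,\N,u)$ equals the value of $t$ on $(\F,\pi^*\F)$ with the adjunction map. So $t$ depends only on $\F$, and we call it $\tau_Y(\F)$. An exact sequence $0\to\F'\to\F\to\F''\to0$ extends to an exact sequence of triples with middle entries $\ker(\pi^*\F\to\pi^*\F'')$, $\pi^*\F$ and $\pi^*\F''$. Thus $\tau_Y$ is additive.

The triples $(\F,0,0)$ show that $\tau_Y=\tau_B$ on sheaves supported on $B$. The triples $(\pi_*\N,\N,\mathrm{id})$ then show that $\tau_Y\pi_!=\pi_*\tau_{\widetilde Y}$. By induction and Proposition \ref{prop:smooth}, it follows that \eqref{eq:char} holds whenever $g$ factors through $B$ or through $\widetilde Y$.

For general $g$, the map $Z\times_Y\widetilde Y\to Z$ is an isomorphism off $Z\times_YB$. So $G(Z)$ is generated by the images of $G(Z\times_Y\widetilde Y)$ and $G(Z\times_YB)$. By Lemma \ref{lem:gen}, it is generated by classes $h_!\alpha$, where $h:Z'\to Z$ has nonsingular source and $gh$ factors through $\widetilde Y$ or $B$. For these classes,
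\[
\tau_Y(g_!h_!\alpha)=(gh)_*\tau_{Z'}(\alpha)=g_*\tau_Z(h_!\alpha)
\]
by Proposition \ref{prop:smooth}.
\end{proof}

\begin{definition}
The \emph{fundamental class} of an almost complex space is $[X]:=\tau_X(\OO_X)$. For a complex vector bundle $L$ on $X$, put $\RR(X,L):=\langle L,[X]\rangle\in\mathbb Z$.
\end{definition}

\section{The Riemann-Roch formula and its invariance}\label{sec:final}

From now on we drop the bars from $|Y|$.

\subsection{Proof of Theorem \ref{thm:A}}
The union of two equivalent atlases tamed by $\omega$ is tamed by $\omega$, and each is a refinement of the union. So they give the same class. For manifolds, $[X]$ is the Dirac class by \eqref{eq:tau}, since $\omega$ tames $J$.

Let $X$ be a compact complex space, with its atlas of one chart. The homomorphisms of \cite{BFM79,Lev} commute with proper maps, and send a locally free sheaf on a compact manifold to its Dolbeault class, as $\tau$ does. After blowing up a Fitting ideal and resolving, a coherent sheaf on a manifold becomes locally free modulo torsion. So the induction of Lemma \ref{lem:gen} shows that $G(X)$ is generated by direct images of locally free sheaves on manifolds. Hence the two homomorphisms agree. This proves (1).

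Part (2) follows from Theorem \ref{thm:res} and Lemma \ref{lem:symp}. The closed forms taming a given $J$ form a convex set, and $\varepsilon$ can be chosen uniformly along a path of partitions of unity. Applied to the union of two atlases, this shows that the deformation class is independent of all choices.

For (3), the sheaves $\pi_*\OO_{\widetilde X}/\OO_X$ and $R^i\pi_*\OO_{\widetilde X}$, $i>0$, are coherent. The annihilator of their sum defines a closed subscheme whose support is the locus of non-rational singularities. Applying Lemma \ref{lem:gen} to it gives $[\OO_X]=\pi_![\OO_{\widetilde X}]+\sum_jg_{j!}\alpha_j$. Theorem \ref{thm:GRR} now gives, for any reduced almost complex space,
\begin{equation}\label{eq:class}
[X]=\pi_*[\widetilde X]+\sum_jg_{j*}\big(V_j\cap[Z_j]\big),\qquad V_j=\alpha_j^\infty .
\end{equation}
In the symplectic case the $Z_j$ are symplectic by Lemma \ref{lem:symp}. Formula \eqref{eq:RR} follows from the Atiyah-Singer index theorem on $\widetilde X$ and the $Z_j$.\qed

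\subsection{Proof of Theorem \ref{thm:B}}
By Theorem \ref{thm:Mal}(3), $\phi$ identifies the sheaves $\A$. So we may assume that $X=X'$ carries two equivalent atlases, tamed by $\omega$ and $\omega'$ respectively. The regular part is the same for both, being the set where $\dim T_xX$ equals the local dimension. We show that the union of the atlases is almost complex. This needs an argument, since $\omega$ and $\omega'$ are not assumed to agree on $T_xX$ at singular points.

Fix $x$. Call $\Pi\subset T_xX$ a \emph{limit plane} if it is a limit of tangent spaces at regular points tending to $x$. This notion does not depend on the chart. By continuity, a limit plane is invariant under the complex structures of all charts, and $\omega=\omega'$ on it. So $\omega|_\Pi$ tames all these structures.

\begin{lem}\label{lem:limit}
For any two charts $a,b$ of the union containing $x$, the map $J_a+J_b$ is invertible on $T_xX$. Moreover $J_a=J_b$ on $T_xX/\Pi$ for every limit plane $\Pi$.
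\end{lem}
\begin{proof}
Consider $\psi:R_b\to\widehat\A_x/\bar\m_a\widehat\A_x=R_a$. On cotangent spaces it sends a covector $\alpha$ of type $(1,0)$ for $J_b$ to its $(1,0)$-part for $J_a$, which is
\begin{equation}\label{eq:cot}
-\tfrac i2\,\alpha\circ(J_a+J_b).
\end{equation}
Each nonzero vector $v$ of the tangent cone of the chart $a$ lies in a limit plane \cite{Whi}. So $\omega(v,(J_a+J_b)v)>0$. Hence the linear parts of the elements of $\psi(\m_b)$ have no common zero on the tangent cone except the origin. This means that $\psi(\m_b)R_a$ is a reduction of $\m_a$. In particular $\psi$ is finite.

The rings $R_a,R_b$ are domains of the same dimension, so $\psi$ is injective. Their multiplicities satisfy $e(R_a)=\deg(\psi)\,e(R_b)$. By symmetry, both $\psi$ and the analogous map $R_a\to R_b$ have degree one. Their composite $\theta:R_a\to R_a$ is thus finite and birational. It extends to an automorphism of the normalization $\widetilde R_a$, which is a finite $R_a$-module. The ascending chain
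\[
R_a\subset\theta^{-1}R_a\subset\theta^{-2}R_a\subset\dots\subset\widetilde R_a
\]
must stabilize, so $\theta(R_a)=R_a$. Hence $\psi$ is onto, and \eqref{eq:cot} shows that $J_a+J_b$ is invertible.

We can now apply Lemma \ref{lem:formal} with $Y=X$. For $f\in\m_b$, it shows that the $(0,1)$-part of $df_x$ for $J_a$ is
\[
\sum_k(D_k\psi f)(x)\,dq_k .
\]
The formation of the module of derivations commutes with completion. So the value of $D_k$ at $x$ is the value of a holomorphic vector field on the chart $a$. Such a field is tangent to $X$ at regular points, so its value at $x$ lies in every limit plane $\Pi$. Suppose $df_x$ vanishes on $\Pi$. Then so does its $(1,0)$-part $d(\psi f)_x$, and all $(D_k\psi f)(x)$ vanish. Thus the covectors on $T_xX/\Pi$ of type $(1,0)$ for $J_b$ have type $(1,0)$ for $J_a$.
\end{proof}

A convex combination of the complex structures of the union has no real eigenvalue on $\Pi$, by tameness. It has none on $T_xX/\Pi$, by Lemma \ref{lem:limit}. So the union is almost complex. Both atlases refine it, and Theorem \ref{thm:GRR} gives $[X]=[X']$.

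Theorem \ref{thm:res} for the union gives a single manifold $\widetilde X$ which is the resolution for both atlases. On it $\pi^*\omega=\pi^*\omega'$, by density. Choose $\eta$ as in Lemma \ref{lem:symp} for the union. Applying that lemma to each atlas separately shows that $\pi^*\omega+\varepsilon\eta$ tames both almost complex structures. So the deformation classes agree.

Finally, $g^*\omega=g^*\omega'$ for every nonsingular $X$-scheme $g:Z\to X$. Indeed, the two forms have the same pullback to the resolution of $(Z\times_X\widetilde X)_{\rm red}$, which maps onto $Z$, and regular values are dense. In the K\"ahler case, pairing \eqref{eq:class} for the union with $L^m$ and with $L'^m$ therefore gives the same integrals \eqref{eq:RR}. By Theorem \ref{thm:A}(1) these pairings are $\chi(X,L^m)$ and $\chi(X',L'^m)$.\qed

\begin{proof}[Proof of Corollary \ref{cor:C}]
Work with the union of the two atlases, which has two charts. In the Grothendieck group of varieties over $X$ one has $[Y]=[\widetilde Y]-[E]+[B]$, with the notation of the proof of Theorem \ref{thm:GRR}. Induction on the dimension gives a relation $[X]=\sum\pm[Z_j]$ in that group, with nonsingular $X$-schemes $Z_j$, valid for both algebraic structures at once. By \cite{BSY}, $T_{y*}(X)$ is the corresponding sum of direct images of the classes $T_{y*}(Z_j)$. These depend only on the homotopy class of the almost complex structure of $Z_j$, which is the same for both charts. The last assertion follows from Theorem \ref{thm:B}, since uniruledness of projective manifolds is invariant under symplectic deformation \cite{Kol,Rua}.
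\end{proof}

\subsection{Examples}
Symplectic spaces without a given complex structure are easy to produce. Let a compact group $K$ act linearly on a projective variety $Y$, and let $P$ be a principal $K$-bundle over a closed symplectic manifold. Then $P\times_KY$ is a symplectic space, with product charts and a form as in Lemma \ref{lem:symp}. One may further perform symplectic blow-ups or sums inside the regular part. We now treat the quotients of \cite{DIR}.

\begin{prop}\label{prop:circle}
Let $(M,\omega,\mathcal J)$ be a compact connected Hamiltonian $S^1$-manifold prequantized by $L$. Assume that $0$ is an interior value of $\mathcal J$ and that the action is free on $\mathcal J^{-1}(0)\setminus M^{S^1}$. Then $X=\mathcal J^{-1}(0)/S^1$ has an almost complex atlas for which
\[
\RR^{S^1}(M,L)=\RR(X,L_0),
\]
where $L_0$ is the line bundle induced by $L$.
\end{prop}
\begin{proof}
Near each fixed component $F\subset\mathcal J^{-1}(0)$, the local normal form identifies $M$ with a bundle $P\times_KV$ over $F$. Here $K$ is compact, and $V=V^+\oplus V^-$ is split by the signs of the weights. Put
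\[
C=V/\!/\C^*,\qquad C'=\{v\in V: v^+\neq0\}/\C^* .
\]
The cone $C$ is toric, so it has rational singularities. By the freeness assumption it is smooth off its vertex. The orbifold $C'$ maps to $C$, isomorphically off the vertex.

Choose an invariant tame almost complex structure on $M$ which near $F$ restricts to that of $V$ on the fibers. Apply it to the generator of the action. The flow of the resulting vector field is strictly monotone for $\mathcal J$ off $M^{S^1}$, and near $F$ it is the action of $\R_+\subset\C^*$. Thus $X$ is identified near $F$ with $P\times_KC$. For small $\varepsilon>0$ the flow defines a map $\sigma:M_\varepsilon\to X$ from the reduced orbifold $(M_\varepsilon,\omega_\varepsilon)$. This map is a diffeomorphism over the complement of the fixed components, and is induced by $C'\to C$ near $F$.

Cover $F$ by small open sets $U$ with trivializations of $P$ and with complex structures tamed by $\omega|_F$. The product structure on $U\times V$ is tame near the zero section. So for small $\varepsilon$ its quotient on $U\times C'$ is tamed by $\omega_\varepsilon$ near $\sigma^{-1}(F)$. As charts of $X$, take small neighborhoods of $U\times\{0\}$ in $U\times C$, together with charts tamed by $\omega_\varepsilon$ which cover the rest and stay away from the fixed components. Off these components the atlas is tamed by $\omega_\varepsilon$. On $F$, the complex structures respect the splitting $TF\oplus T_0C$, are tame on the first summand and agree on the second. So the atlas is almost complex, and \eqref{eq:class} gives $\RR(X,L_0)=\RR(\widetilde X,\pi^*L_0)$.

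On the other hand, $\RR^{S^1}(M,L)=\RR(M_\varepsilon,\sigma^*L_0)$ by \cite[Theorem 2.9]{MS}, as $L$ is equivariantly pulled back from $X$ near the zero level. Formula \eqref{eq:J} gives almost complex structures on $M_\varepsilon$ and $\widetilde X$ which agree off the fixed components, and the first is tamed by $\omega_\varepsilon$. Near $F$ we have $\widetilde X=P\times_KC''$, where $C''$ is the functorial resolution of $C$. Take the partition of unity near $F$ to be pulled back from $F$. Both structures then restrict to the given ones on the fibers and project to the same one on $F$. Structures with this property form an affine space. So after a simultaneous homotopy, both are defined near $F$ by one connection on $P$.

Choose a $K$-equivariant projective compactification of $C$ which is smooth off the vertex. It gives compactifications $\overline{C'}$ and $\overline{C''}$. Kawasaki's index formula \cite{Kaw} is local, and $L_0$ is pulled back from $F$ near $F$. Therefore
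\[
\RR(M_\varepsilon,\sigma^*L_0)-\RR(\widetilde X,\pi^*L_0)
=\sum_F\Big(\RR\big(P\times_K\overline{C'},L|_F\big)-\RR\big(P\times_K\overline{C''},L|_F\big)\Big).
\]
Both fibers are rational varieties with at most quotient singularities, so they have Todd genus one. By the product formula \cite[Appendix B]{MS}, both terms for $F$ equal $\RR(F,L|_F)$.
\end{proof}

We close by showing that the regularity assumption in Theorem \ref{thm:B} cannot be lowered.

\begin{prop}\label{prop:sharp}
For every integer $r\ge1$ there are locally irreducible projective curves $X,X'$ with K\"ahler forms $\omega,\omega'$ of area one, and a homeomorphism $\phi:X\to X'$, with the following properties. The maps $\phi$ and $\phi^{-1}$ locally extend to $C^r$ maps, $\phi^*\omega'=\omega$ on the regular part, and $\chi(X',\OO_{X'})=\chi(X,\OO_X)+1$.
\end{prop}
\begin{proof}
Let $a=r+3$. The largest integer outside the semigroup generated by $a$ and $a+1$ is $N=a^2-a-1$. Put $x=t^a$, $y=t^{a+1}$ and $z=t^N$. Obtain $X$ and $X'$ from $\PP^1$ by replacing the local ring at $t=0$ by $\C\{x,y\}$ and $\C\{x,y,z\}$, viewed as subrings of $\C\{t\}$. The first has codimension one in the second, which gives the last assertion.

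Choose rotation invariant K\"ahler forms of area one with potentials $|x|^2+|y|^2$ and $|x|^2+|y|^2+|z|^2$ near $t=0$. Let $\phi(t)=\lambda(|t|^2)\,t$ be the radial area preserving homeomorphism. It is a diffeomorphism off $t=0$. Up to a common factor, the areas of the disc $|t|^2\le s$ for small $s$ are
\[
as^a+(a+1)s^{a+1}\qquad\text{and}\qquad as^a+(a+1)s^{a+1}+Ns^N .
\]
Taking $a$-th roots shows that $\lambda$ is analytic near $s=0$, with $\lambda=1+O(s^{N-a})$. Since $s=|x|^{2/a}$ and $2(N-a)/a>r$, we see that $\lambda$ is a $C^r$ function of $x$. The same holds for the factor defining $\phi^{-1}$, so $\phi^{-1}$ extends to a $C^r$ map.

On $X$ we have $t^N=y^{a-1}/x$, and $|y|\le|x|$ near the origin. Let $\kappa$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $h=\kappa(|y/x|^2)\,y^{a-1}/x$ extends $t^N$. It is smooth off the origin of $\C^2$ and homogeneous of degree $a-2>r$, so it is $C^r$. Hence $\phi=(\lambda^ax,\lambda^{a+1}y,\lambda^Nh)$ also extends to a $C^r$ map.
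\end{proof}

\end{document}
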